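\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[parfill]{parskip}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\set}[1]{\left\{#1\right\}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}

\begin{document}
\title[Sharpness of Thermal Deconfinement]{Sharpness of the Thermal Deconfinement Transition in Potts Lattice Gauge Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Duncan and Schweinhart~\cite{DS23} studied the sharpness of deconfinement for Potts lattice gauge theory in codimension two, where the theory is dual to the Potts model. We prove a sharpness theorem in a setting with no such dual: $q$-state Potts lattice gauge theory at positive temperature, in three or more space dimensions. For every $q\geq 2$ and every temporal extent there is a single critical coupling. Above it, Polyakov loops have long-range order. Below it, their correlations decay at least stretched-exponentially in every Gibbs state, so the susceptibility is finite and the quark potential grows at least like a power of the distance. This covers Wilson's $\Z(2)$ and $\Z(3)$ theories in $3+1$ dimensions. The proof combines reflection positivity in diagonal planes with a structure theorem for rare increasing events in the plaquette random-cluster model.
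\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper concerns the deconfinement transition of lattice gauge theories with finite cyclic gauge group. Such a theory confines static charges when its coupling $\beta$ is small and releases them when $\beta$ is large. The transition is called sharp if the two regimes meet at one point, with no interval of intermediate behavior between them. Aizenman, Chayes, Chayes, Fr\"ohlich, and Russo~\cite{ACCFR} gave the question a geometric form and treated independent plaquettes in $\Z^3.$ For gauge theory itself, the model result is the following.

\begin{Theorem}[Duncan, Schweinhart~\cite{DS23}]\label{thm:DS}
Ising lattice gauge theory on $\Z^3$ has a critical coupling $\beta_c$ with the following property. For square loops $\gamma$ of growing size, $-\log\E(W_\gamma)$ is asymptotic to a positive multiple of the area of $\gamma$ if $\beta<\beta_c,$ and to a positive multiple of its perimeter if $\beta>\beta_c.$
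\end{Theorem}

The area law in this statement goes back to~\cite{BLP,LP}. The result of~\cite{DS23} covers $q$-state Potts theories with spins on the $(d-2)$-cells of $\Z^d,$ subject to a conjecture on slab percolation when $q>2.$ In each of these cases the plaquettes are dual to edges, so the problem becomes one about paths in a random graph. In four spacetime dimensions plaquettes are dual to plaquettes, and this reduction is lost. To our knowledge, sharpness has been proven there only for large $q,$ by Laanait, Messager, and Ruiz~\cite{LMR}. See~\cite{DS26} for a recent account of the conjectures.

We work at positive physical temperature $1/T,$ that is, on the lattice $\Z^d\times(\Z/T\Z).$ The order parameter is then the Polyakov loop, the Wilson loop that winds once around the time circle. If $G(x)$ is the correlation of two Polyakov loops at displacement $x,$ then $-T^{-1}\log G(x)$ is the free energy of a static quark--antiquark pair, and deconfinement means that it stays bounded. This is the transition studied by Svetitsky and Yaffe~\cite{SY} and, rigorously, by Borgs and Seiler~\cite{BS}. We show that it is sharp for Potts lattice gauge theory whenever $d\geq 3,$ for all $q$ and $T.$

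When $T=1$ the Polyakov loops form a classical Potts model. Sharpness is then due to Aizenman, Barsky, and Fern\'andez~\cite{ABF} for $q=2,$ and to Duminil-Copin, Raoufi, and Tassion~\cite{DRT} in general. Both proofs explore a cluster along its paths. When $T\geq 2,$ the cellular representation of~\cite{HS,DS23} expresses $G(x)$ as the probability that two loops are homologous in a random complex. The chain that witnesses this may cross a separating plane in an arbitrarily complicated cycle, and it need not pass through any other Polyakov loop. There is therefore no cluster of loops to explore.

Our proof does without exploration. Its first ingredient says that an increasing event of probability $e^{-a}$ becomes likely once $\beta$ is raised slightly and a \emph{deterministic} set of $a^{C}$ plaquettes is added. For product measures this is in the spirit of the theorems of Kahn, Kalai, and Linial~\cite{KKL} and Friedgut~\cite{Friedgut}, and of the isoperimetric conjectures for small sets made by Kahn and Kalai~\cite{KK}. We pass to dependent measures through the sequential encoding of Graham and Grimmett~\cite{GG}.

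The second ingredient is reflection positivity~\cite{FILS} in both coordinate and diagonal planes. We use it to fold configurations of observables, much as in the inequalities of Messager and Miracle-Sol\'e~\cite{MMS}. We also use it to prove an infrared bound for arbitrary local observables. That bound is modeled on the sliding-scale bound of Aizenman and Duminil-Copin~\cite{AD}, and difference estimates like the ones in its proof appear in work of Qiu~\cite{Qiu}.

\section{Background and Main Results}\label{sec:background}

Fix integers $d\geq 3,$ $q\geq 2,$ and $k\geq 0,$ and a finite cell complex $K.$ Let $X=\Z^d\times K,$ where $\Z^d$ has its cubical structure. The case of physical interest is $d=3,$ $k=1,$ and $K$ a circle with $T$ edges.

Chains are finite and have coefficients in $\Z_q,$ and homology is unreduced. The $(k+1)$-cells of $X$ are called \emph{plaquettes}. A spin configuration is a cochain $f\in C^k(X;\Z_q),$ and a plaquette $\sigma$ is \emph{flat} if $f(\partial\sigma)=0.$ We write $\abs{x}$ for the supremum norm on $\Z^d.$

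\begin{Definition}
Potts lattice gauge theory (PLGT) with coupling $\beta>0$ on a finite subcomplex of $X$ gives a configuration $f$ probability proportional to
\[\exp\left(\beta\cdot\#\set{\sigma:\sigma\text{ is flat}}\right).\]
Its limit on the boxes $[-n,n]^d\times K$ is the free state $\nu_\beta.$ The limit with all spins outside the box set to zero is the wired state $\nu_\beta^{\mathbf{w}}.$
\end{Definition}

For $k=1$ and $q\in\set{2,3},$ this is Wilson's theory with gauge group $\Z(q)$ after a rescaling of $\beta.$ We write $\nu(F)$ for the expectation of $F.$ For a $k$-chain $\gamma,$ let $W_\gamma(f)=\exp(2\pi i f(\gamma)/q).$

\begin{Definition}
Fix a $k$-cycle $\ell$ of $K$ that is not a boundary, and let $\ell_x=\set{x}\times\ell.$ The Polyakov correlation and the critical coupling are
\[G_\beta(x)=\nu_\beta\left(W_{\ell_0-\ell_x}\right),\qquad \beta_c=\inf\set{\beta:\inf_{x\in\Z^d}G_\beta(x)>0}.\]
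\end{Definition}

\begin{Theorem}\label{thm:main}
We have $0<\beta_c<\infty,$ and the following hold.
\begin{itemize}
\item If $\beta>\beta_c,$ then $\inf_x G_\beta(x)>0$ and $\nu_\beta^{\mathbf{w}}(W_{\ell_0})>0.$
\item If $\beta<\beta_c,$ then there is a $c>0$ so that every Gibbs state $\nu$ at coupling $\beta$ satisfies $\nu(W_{\ell_0})=0$ and
\[\abs{\nu\left(W_{\ell_0-\ell_x}\right)}\leq \exp\left(2-\abs{x}^{c}\right)\qquad\text{for all }x\in\Z^d.\]
\end{itemize}
\end{Theorem}

In particular, the susceptibility $\sum_x G_\beta(x)$ is finite for all $\beta<\beta_c.$ The thresholds for infinite susceptibility, for long-range order, and for a non-zero Polyakov loop expectation all coincide, and there is no power-law phase between them. The quark potential is bounded above $\beta_c$ and grows at least like $\abs{x}^c$ below it.

The theorem has two limitations. The exponent $c$ depends on $\beta,$ and we do not obtain the expected exponential decay. Also, $K$ must be finite, so the zero-temperature area law/perimeter law conjecture on $\Z^4$ (Conjecture 1 of~\cite{DS26}) is not settled here.

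The proof uses the following representation, due to Hiraoka and Shirai~\cite{HS} for prime $q$ and extended to all $q$ in~\cite{DS23}. For a set of plaquettes $P,$ let $Z(P)$ be the group of configurations that are flat on $P.$

\begin{Definition}
The plaquette random-cluster model (PRCM) on a finite subcomplex of $X$ gives a set of plaquettes $P$ probability proportional to $(e^\beta-1)^{\abs{P}}\abs{Z(P)}.$ Its increasing limit on the boxes $[-n,n]^d\times K$ is denoted by $\mu_\beta.$
\end{Definition}

One obtains $P$ from $f$ by keeping each flat plaquette independently with probability $1-e^{-\beta}.$ In finite volume, $f$ is uniform on $Z(P)$ given $P.$ Let $V_\gamma$ be the event that $\gamma$ is the boundary of a chain supported on $P.$ Then
\begin{equation}\label{eq:ES}
\nu_\beta(W_\gamma)=\mu_\beta(V_\gamma).
\end{equation}
These facts are proven for $\Z^d$ in Section 5 of~\cite{DS23}, and hold on $X$ for the same reasons. In finite volume, (\ref{eq:ES}) is the orthogonality of characters. Both sides increase with the volume, so the limits exist and are invariant under all symmetries of $\Z^d.$

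Our second result is the structure theorem mentioned above. An event is \emph{local} if it depends on finitely many plaquettes.

\begin{Theorem}\label{thm:coalition}
Let $0<\beta<\beta'.$ There is a constant $C$ with the following property. If $a\geq 2$ and $A$ is an increasing local event with $\mu_\beta(A)\geq e^{-a},$ then there is a set $S$ of at most $a^C$ plaquettes so that
\[\mu_{\beta'}\left(P\cup S\in A\right)\geq 1/2.\]
\end{Theorem}

We call $S$ a coalition. The measure in the conclusion is not conditioned on $S\subset P,$ and this is essential for the application.

\section{Outline}

Suppose that $G_\beta(x)\geq e^{-a},$ with $a$ at most a small power of $\abs{x}.$ In Part 1 we amplify this small correlation into an almost sure identity. Section~\ref{sec:tools} collects monotonicity and hypercontractivity estimates, and Section~\ref{sec:coalition} proves Theorem~\ref{thm:coalition}. Section~\ref{sec:observables} then produces, at a slightly larger coupling, a few bounded local observables whose product is very nearly equal to one. One of them lies near $0$ and carries the charge of a Polyakov loop. Another lies near $x,$ and the rest are neutral.

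In Part 2 we show that no such identity can hold below $\beta_c.$ Section~\ref{sec:RP} proves that a charged local observable is almost uncorrelated with a distant half-space. In Section~\ref{sec:folding} we fold the observables across mirrors until those on one side of a wide gap fit in a small cube, where that bound applies. Section~\ref{sec:proof} assembles the proof and treats general Gibbs states.

Constants $c$ and $C$ may change from line to line. They may depend on $d,k,q,K,$ and the fixed couplings in a statement, but never on an event, a set of plaquettes, or the point $x.$

\part{Coalitions in the Plaquette Random-Cluster Model}

\section{Monotonicity and Hypercontractivity}\label{sec:tools}

Let $I_\sigma$ be the indicator of $\sigma\in P,$ and let $\Cov_s$ denote covariance under $\mu_s.$

\begin{Lemma}\label{lemma:basic}
For each compact interval of positive couplings there is a $c_0>0$ so that the following hold for $\beta\leq\beta'$ in that interval and any finite set of plaquettes $D.$
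\begin{enumerate}
\item[(a)] For $\sigma\notin D,$ the probability $\mu_\beta(\sigma\in P\mid P\cap D=\zeta)$ lies in $[c_0,1-c_0]$ and is increasing in $\zeta.$ It grows by at least $c_0(\beta'-\beta)$ when $\beta$ is replaced by $\beta'.$
\item[(b)] If $h$ and $h'$ are increasing local functions, then $\Cov_\beta(h,h'\mid P\cap D)$ is non-negative and has mean at most $\Cov_\beta(h,h').$
\item[(c)] If $h\geq 0$ is a non-zero increasing local function, then
\[\int_\beta^{\beta'}\sum_\sigma\Cov_s(h,I_\sigma)\,ds\leq\max h,\qquad \int_\beta^{\beta'}\sum_\sigma\frac{\Cov_s(h,I_\sigma)}{\mu_s(h)}\,ds\leq\log\frac{\max h}{\mu_\beta(h)}.\]
\end{enumerate}
\end{Lemma}

\begin{proof}
In finite volume, the odds that $\sigma\in P$ given all other plaquettes are
\[\frac{e^\beta-1}{\abs{\set{f(\partial\sigma):f\in Z(P\setminus\sigma)}}}.\]
The denominator lies between $1$ and $q$ and decreases as $P$ grows. So the FKG lattice condition holds, and the measure is monotonic and increasing in $\beta$ (see Chapter 2 of~\cite{Grimmett}). Raising the coupling at $\sigma$ alone multiplies its conditional odds by $(e^{\beta'}-1)/(e^\beta-1),$ and raising it elsewhere can only increase them. This gives (a).

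Part (b) follows from the FKG inequality and the law of total covariance, because the conditional means of $h$ and $h'$ are increasing. For (c), use the finite-volume identity
\[\frac{d}{ds}\mu_s(h)=\frac{1}{1-e^{-s}}\sum_\sigma\Cov_s(h,I_\sigma).\]
All three statements pass to the limit, the last by Fatou's lemma.
\end{proof}

Let $E$ be a finite ordered set of plaquettes, $S$ a finite set of plaquettes, and $u\in[0,1]^E.$ Define $\Phi^S_\beta(u)\subset E$ one plaquette at a time. Let $\psi^S_{\beta,\sigma}(u)$ be the probability under $\mu_\beta(\,\cdot\mid S\subset P)$ that $\sigma\in P,$ given the earlier decisions, and include $\sigma$ if $u_\sigma\leq\psi^S_{\beta,\sigma}(u).$ When $u$ is uniform, the result has the law of $P\cap E$ under that conditioned measure. We omit $S$ when it is empty.

Suppose that $S\subset S',$ $\beta\leq\beta',$ and $v_\sigma\leq u_\sigma+c_0(\beta'-\beta)$ for all $\sigma\notin S'.$ Then induction and Lemma~\ref{lemma:basic}(a) give
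\begin{equation}\label{eq:order}
\Phi^S_\beta(u)\subset\Phi^{S'}_{\beta'}(v),\qquad \psi^{S'}_{\beta',\sigma}(v)\geq\psi^S_{\beta,\sigma}(u)+c_0(\beta'-\beta)\quad(\sigma\notin S').
\end{equation}

We use hypercontractivity in the following form.

\begin{Theorem}[Ahlswede, G\'acs~\cite{AG}]\label{thm:AG}
Let $(\xi,\xi')$ be a pair of finite-valued random variables whose joint support is a connected bipartite graph. Then there is a $b\in(1,2)$ so that
\[\E\left[g(\xi)h(\xi')\right]\leq\|g(\xi)\|_b\,\|h(\xi')\|_b\qquad\text{for all }g,h\geq 0.\]
If finitely many independent pairs satisfy this inequality with the same $b,$ then so does the pair of vectors that they form.
\end{Theorem}

\begin{Corollary}\label{cor:close}
For each $\eta>0$ there are $b\in(1,2)$ and a coupling of two uniform variables on $[0,1],$ called the $\eta$-close coupling, under which they differ by at most $\eta$ and the following holds. If the pairs $(U_\sigma,U'_\sigma)_{\sigma\in E}$ are independent, and each has either the $\eta$-close or the independent coupling, then
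\[\Prob(U\in D,\,U'\in D')\leq\left(\Prob(U\in D)\,\Prob(U'\in D')\right)^{1/b}\]
for all measurable sets $D$ and $D'.$
\end{Corollary}

\begin{proof}
Divide $[0,1]$ into equal intervals of length at most $\eta/2.$ Let $\xi$ be a uniformly chosen interval. Obtain $\xi'$ by moving to each neighboring interval with probability $1/3$ and otherwise staying put. Now pick uniform points of $\xi$ and $\xi'$ independently. Apply Theorem~\ref{thm:AG} to the conditional probabilities of $D$ and $D'$ given the intervals.
\end{proof}

\section{Small Coalitions}\label{sec:coalition}

\subsection{Product Measures}

Let $\Prob_p$ be the product measure of density $p$ on the subsets of a finite set.

\begin{Proposition}\label{prop:product}
For $0<\epsilon<1/8$ there is a $C=C(\epsilon)$ so that the following holds. If $a\geq 2$ and $A$ is increasing with $\Prob_{1/2}(A)\geq e^{-a},$ then $\Prob_{1/2+3\epsilon}(\omega\cup S\in A)\geq 3/4$ for some set $S$ with $\abs{S}\leq a^C.$
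\end{Proposition}

Conditioning on $A$ may produce a mixture of many different mechanisms. We single one out by solving an extremal problem, whose solution is itself hypercontractive.

\begin{proof}
Set $p_j=1/2+j\epsilon.$ Let $w\subset y\subset z$ be the standard coupling of the product measures of densities $p_0,p_1,p_2,$ with law $\Prob.$ This triple is a Markov chain. The pair $(y,z)$ satisfies Theorem~\ref{thm:AG} with an exponent $b_0=b_0(\epsilon).$ Fix $b\in(b_0,2).$

\emph{The extremal measure.} Choose $g,h\geq 0$ with $\|g(y)\|_b=\|h(z)\|_b=1$ to maximize
\[\lambda=\E\left[I_A(w)\,g(y)\,h(z)\right].\]
Constant functions show that $\lambda\geq e^{-a}.$ Define
\[\varphi(y)=\Prob(w\in A\mid y),\qquad \hat h(y)=\E[h(z)\mid y],\qquad u=\varphi g,\qquad \hat u(z)=\E[u(y)\mid z].\]
The equality case of H\"older's inequality gives
\begin{equation}\label{eq:EL}
\lambda g^{b-1}=\varphi\hat h,\qquad \lambda h^{b-1}=\hat u.
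\end{equation}
Let $\pi$ have density $I_A(w)g(y)h(z)/\lambda$ with respect to $\Prob.$ By (\ref{eq:EL}), its $y$- and $z$-marginals have densities $g^b$ and $h^b.$ Testing maximality against $gI_D$ and $hI_{D'}$ shows that, for all $D$ and $D',$
\begin{equation}\label{eq:pihyper}
\pi(y\in D,\,z\in D')\leq\left(\pi(y\in D)\,\pi(z\in D')\right)^{1/b}.
\end{equation}

Put $\kappa=b/b_0-1.$ Jensen's inequality and hypercontractivity with exponent $b_0$ yield
\[\kappa\,\E_\pi\log(gh)\leq\log\frac{\E[(gh)^{1+\kappa}]}{\lambda}\leq\log\frac{1}{\lambda}\leq a.\]
So the relative entropy of $\pi$ with respect to $\Prob,$ which equals $\E_\pi\log(gh)-\log\lambda,$ is at most $Ca.$

Let $t_i(y)$ be the total variation distance between the laws of the $i$-th coordinates $(w_i,z_i)$ given $y$ under $\pi$ and under $\Prob.$ These pairs are conditionally independent under $\Prob.$ By superadditivity of relative entropy and Pinsker's inequality,
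\begin{equation}\label{eq:pinsker}
\sum_i\E_\pi\left[t_i(y)^2\right]\leq Ca.
\end{equation}

\emph{Few coordinates matter for $y.$} Write $y^i$ for $y$ with its $i$-th coordinate set to zero. Fix $\eta=\eta(\epsilon)\in(0,1/2)$ so small that
\begin{equation}\label{eq:eta}
(1-2\eta)^{b/(b-1)}\,\frac{1-p_2}{p_2}\geq\frac{1-p_3}{p_3},
\end{equation}
and define
\[D_i=\set{y:u(y^i)<(1-\eta)u(y)},\qquad D_i'=\set{z:\hat u(z^i)<(1-2\eta)\hat u(z)}.\]
We claim that
\begin{equation}\label{eq:count}
\sum_i\pi(y\in D_i)\leq Ca.
\end{equation}
Let $y\in D_i,$ so that $y_i=1$ and $u(y)>0.$ By (\ref{eq:EL}), $u$ is a constant times a product of positive powers of $\varphi$ and $\hat h.$ Hence one of these two functions drops by a factor of at least $1-\eta'$ from $y$ to $y^i,$ for some $\eta'=\eta'(\epsilon)\in(0,1/2).$

If $\varphi$ does, then the identity
\[\pi(w_i=0\mid y)=\frac{\epsilon}{p_1}\cdot\frac{\varphi(y^i)}{\varphi(y)}\]
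gives $t_i(y)\geq\epsilon\eta'.$ Otherwise, $\varphi(y^i)\geq\varphi(y)/2$ and $\hat h(y^i)\leq(1-\eta')\hat h(y).$ We always have $\hat h(y^i)\geq\epsilon\hat h(y),$ so (\ref{eq:EL}) gives $\pi(y^i)\geq c\,\pi(y).$ In addition, the identity
\[\pi(z_i=1\mid y^i)=\frac{\epsilon}{1-p_1}\cdot\frac{\hat h(y)}{\hat h(y^i)}\]
gives $t_i(y^i)\geq\epsilon\eta'.$ Thus $\pi(y\in D_i)\leq C\pi(t_i\geq\epsilon\eta'),$ and (\ref{eq:count}) follows from (\ref{eq:pinsker}).

\emph{The coordinates that matter for $z$ lie in a fixed set.} Since $\hat u(z^i)=\E[u(y^i)\mid z],$ we have
\[\frac{\hat u(z^i)}{\hat u(z)}\geq\E_\pi\left[\frac{u(y^i)}{u(y)}\,\Big|\,z\right]\geq(1-\eta)\left(1-\pi(y\in D_i\mid z)\right).\]
It follows that $\pi(y\in D_i\mid z)\geq\eta$ for $z\in D_i'.$ Inserting this in (\ref{eq:pihyper}) and rearranging,
\[\pi(z\in D_i')\leq C\,\pi(y\in D_i)^{1/(b-1)}.\]
The exponent exceeds one. Let $S=\set{i:\pi(y\in D_i)>\tau}.$ By (\ref{eq:count}),
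\[\abs{S}\leq Ca/\tau,\qquad\sum_{i\notin S}\pi(z\in D_i')\leq Ca\tau^{c}.\]
Take $\tau$ to be a negative power of $a$ for which the last sum is at most $1/4.$

\emph{Domination.} If $z_i=1$ and $z\notin D_i',$ then (\ref{eq:EL}) and (\ref{eq:eta}) give $\pi(z^i)\geq\frac{1-p_3}{p_3}\pi(z).$ So, for any $\sigma$-algebra $\mathcal{F}$ generated by other coordinates of $z,$
\[\pi(z_i=1\mid\mathcal{F})\leq p_3+\pi(z\in D_i'\mid\mathcal{F}).\]
Sample $z\setminus S$ and $\omega\sim\Prob_{p_3}$ sequentially from the same uniform variables. The probability that $z_i>\omega_i$ is at most $\pi(z\in D_i').$ Hence $z\subset\omega\cup S$ with probability at least $3/4.$ This finishes the proof, because $z\supset w\in A$ almost surely under $\pi.$
\end{proof}

\subsection{Proof of Theorem~\ref{thm:coalition}}

Let $\bar\beta$ be the midpoint of $[\beta,\beta'],$ and let $A$ depend only on the finite set $E.$ We first find a set $S_0$ with
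\begin{equation}\label{eq:conditioned}
\abs{S_0}\leq a^C,\qquad\mu_{\bar\beta}(A\mid S_0\subset P)\geq 3/4.
\end{equation}

Choose $L$ and $\epsilon<1/8$ so that $2^{-L}+3L\epsilon\leq c_0(\bar\beta-\beta).$ For $\omega\in\set{0,1}^{E\times\set{1,\ldots,L}},$ let $u(\omega)_\sigma=\sum_{j}2^{-j}(1-\omega_{\sigma,j}).$ Under $\Prob_{1/2}$ these are uniform variables rounded down. By (\ref{eq:order}), the event $\set{\Phi_\beta(u(\omega))\in A}$ is increasing in $\omega$ and has probability at least $e^{-a}.$ Apply Proposition~\ref{prop:product} to it, and let $S_0$ be the set of plaquettes that own a bit of the resulting coalition.

Under $\Prob_{1/2+3\epsilon},$ the event $u(\omega)_\sigma\leq t$ has probability at most $t+2^{-L}+3L\epsilon.$ So we may couple $\omega$ with a uniform $U\in[0,1]^E$ such that $U_\sigma\leq u(\omega)_\sigma+c_0(\bar\beta-\beta)$ for all $\sigma.$ Adding the coalition changes $u(\omega)$ only on $S_0.$ By (\ref{eq:order}), $\Phi^{S_0}_{\bar\beta}(U)\in A$ with probability at least $3/4,$ which is (\ref{eq:conditioned}).

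It remains to remove the conditioning. Apply Lemma~\ref{lemma:basic}(c) to the indicator of $S_0\subset P.$ This gives an $s$ in the middle third of $[\bar\beta,\beta']$ at which the non-negative numbers
\[m_\sigma=\mu_s(\sigma\in P\mid S_0\subset P)-\mu_s(\sigma\in P)\]
have sum at most $C\abs{S_0}.$ Set $S=S_0\cup\set{\sigma:m_\sigma>\tau},$ and run all samplers on $E\setminus S.$ Give each pair $(U_\sigma,U'_\sigma)$ the $\eta$-close coupling, where $\eta=c_0(\beta'-\bar\beta)/3.$

We have $\Phi^{S_0}_{\bar\beta}(U)\subset\Phi_{\beta'}(U)$ unless $U$ lies in one of the sets
\[D_\sigma=\set{u:\psi^{S_0}_{\bar\beta,\sigma}(u)>\psi_{\beta',\sigma}(u)}.\]
The function $Y_\sigma=\psi^{S_0}_{s,\sigma}-\psi_{s,\sigma}$ is non-negative by (\ref{eq:order}), and its mean is $m_\sigma.$ If $U\in D_\sigma,$ then two applications of (\ref{eq:order}) give
\[\psi^{S_0}_{s,\sigma}(U')\geq\psi^{S_0}_{\bar\beta,\sigma}(U)>\psi_{\beta',\sigma}(U)\geq\psi_{s,\sigma}(U')+\eta,\]
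so $Y_\sigma(U')\geq\eta.$ By Corollary~\ref{cor:close} and Markov's inequality,
\[\Prob(U\in D_\sigma)\leq\left(\Prob(U\in D_\sigma)\,m_\sigma/\eta\right)^{1/b}.\]
Therefore $\Prob(U\in D_\sigma)\leq Cm_\sigma^{1/(b-1)},$ and the sum over $\sigma\notin S$ is at most $C\abs{S_0}\tau^c.$ Take $\tau$ to be a negative power of $a$ that makes this at most $1/4.$ Then $\abs{S}\leq a^C,$ and $\Phi_{\beta'}(U)\cup S\in A$ with probability at least $1/2.$ \qed

\section{From Homology to Local Observables}\label{sec:observables}

An \emph{observable} is a function of finitely many spins with values in the closed unit disk. It is \emph{supported in} $\Lambda\subset\mathbb{R}^d$ if it depends only on cells contained in $\Lambda\times K.$ We call $F$ \emph{charged} if
\[F(f+z)=W_{\ell_0}(z)F(f)\qquad\text{for every cocycle }z\text{ of }X,\]
and \emph{neutral} if $F(f+z)=F(f)$ for every such $z.$ All the cycles $\ell_x$ are homologous in $X,$ so both properties are preserved by the symmetries of $\Z^d.$

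\begin{Proposition}\label{prop:observables}
Let $0<\beta_1<\beta_2.$ There is a constant $C$ with the following property. Let $S\subset E$ be finite sets of plaquettes, $n=\abs{S}+2,$ and $0<\delta<1.$ Suppose that $\ell_0-\ell_x$ bounds a chain supported on $(P\cap E)\cup S$ with $\mu_{\beta_1}$-probability at least $1/2.$

Then there are $\beta\in[\beta_1,\beta_2]$ and a positive integer $r\leq(n/\delta)^C$ so that either $\abs{x}\leq r,$ or there are observables $F_1,\ldots,F_m$ with $2\leq m\leq n$ such that
\begin{itemize}
\item $F_j$ is supported in a cube $x_j+[-r,r]^d,$ where $x_j\in\Z^d,$ $x_1=0,$ and $x_2=x;$
\item $F_1$ is charged and $F_3,\ldots,F_m$ are neutral;
\item $\re\nu_\beta(F_1\cdots F_m)\geq 1-\delta.$
\end{itemize}
\end{Proposition}

We need two lemmas. Let $\mathcal{C}$ be the set of cycles $\ell_0-\ell_x+\partial c$ with $c$ supported on $S.$ The hypothesis says that some member of $\mathcal{C}$ is likely to bound in $P,$ but that member is random. The first lemma chooses it using only a few plaquettes. Define
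\[\chi(\beta)=\max_\sigma\sum_{\sigma'}\Cov_\beta(I_\sigma,I_{\sigma'}).\]

\begin{Lemma}\label{lemma:junta}
Under the hypotheses of Proposition~\ref{prop:observables}, there are $\beta\in[\beta_1,\beta_2]$ with $\chi(\beta)\leq C$ and a set $J\supset S$ with $\abs{J}\leq(n/\delta)^C$ so that
\[\max_{\gamma\in\mathcal{C}}\mu_\beta(V_\gamma\mid P\cap J)\geq 1-\delta/4\]
with probability at least $1/4.$
\end{Lemma}

\begin{proof}
Let $\mathcal{G}$ be the group generated by $\mathcal{C},$ which has at most $q^n$ elements. Let $R(P)$ be the subgroup of those elements that bound a chain supported on $P\cap E.$ Then $h=\log_2\abs{R(P)}$ is increasing and at most $Cn.$ It grows by at least one whenever $R(P)$ grows.

By Lemma~\ref{lemma:basic}(c), we may choose $s$ in the first third and $\beta$ in the last third of $[\beta_1,\beta_2]$ so that $\chi(\beta)\leq C$ and the numbers
\[m_\sigma=\Cov_s(h,I_\sigma)+\Cov_\beta(h,I_\sigma)\]
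have sum at most $Cn.$ Let $J=S\cup\set{\sigma\in E:m_\sigma>\tau},$ and order $E$ with $J$ first.

Say that $\sigma$ is pivotal for $u$ at $s$ if changing $u_\sigma$ can change $R(\Phi_s(u)).$ This does not depend on $u_\sigma.$ As $u_\sigma$ varies, $\Phi_s(u)$ takes two values $P^0\subset P^1.$ Writing $\mathcal{F}$ for the earlier decisions, a uniform $U$ satisfies
\[\Prob(\sigma\text{ is pivotal for }U)\leq\E\left[h(P^1)-h(P^0)\right]=\E\,\frac{\Cov_s(h,I_\sigma\mid\mathcal{F})}{\Var_s(I_\sigma\mid\mathcal{F})}\leq Cm_\sigma,\]
by Lemma~\ref{lemma:basic}. The same bound holds at $\beta.$

Consider the event
\[\mathcal{B}=\set{R(\Phi_s(U))\not\subset R(\Phi_\beta(U'))}.\]
Let $\eta=c_0(\beta_2-\beta_1)/3.$ If all pairs $(U_\sigma,U'_\sigma)$ have the $\eta$-close coupling, then $\mathcal{B}$ is impossible by (\ref{eq:order}). Switch the pairs with $\sigma\notin J$ to the independent coupling, one at a time.

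At the step for $\sigma,$ condition on all the other pairs. Unless $\sigma$ is pivotal for both $U$ and $U',$ the event $\mathcal{B}$ depends on at most one of $U_\sigma$ and $U'_\sigma,$ and its conditional probability does not change. By Corollary~\ref{cor:close}, the step therefore changes $\Prob(\mathcal{B})$ by at most $Cm_\sigma^{2/b}.$ In the end,
\[\Prob(\mathcal{B})\leq C\sum_{\sigma\in E\setminus J}m_\sigma^{2/b}\leq Cn\tau^{2/b-1}\leq\delta/16\]
for a suitable $\tau=(\delta/n)^C.$

With probability at least $1/2,$ the group $R(\Phi_s(U))$ contains a cycle $\gamma(U)\in\mathcal{C}.$ Let $\alpha=\Phi_\beta(U')\cap J,$ which is determined by $U'|_J.$ Given $U$ and $U'|_J,$ the set $\Phi_\beta(U')$ is distributed as $P\cap E$ under $\mu_\beta(\,\cdot\mid P\cap J=\alpha).$ By Markov's inequality, the conditional probability of $\mathcal{B}$ exceeds $\delta/4$ with probability at most $1/4.$ So, with probability at least $1/4,$ the cycle $\gamma(U)$ exists and $\mu_\beta(V_{\gamma(U)}\mid P\cap J=\alpha)\geq 1-\delta/4.$
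\end{proof}

The second lemma says that a typical value of $P\cap J$ has almost no effect on distant spins. Give each cell of $X$ a base point in $\Z^d,$ namely the smallest vertex of its projection, and measure distances between cells by their base points. Let $N_t$ be the set of $k$-cells within distance $t$ of $J.$ We write $\mathcal{I}$ for mutual information under the coupling of $f$ and $P.$

\begin{Lemma}\label{lemma:information}
If $J$ is a finite set of plaquettes and $t\geq 4,$ then
\[\mathcal{I}\left(P\cap J;\,f|_{N_{2t}^c}\right)\leq C\left(1+\chi(\beta)\right)\abs{J}^2t^{-1/2}.\]
\end{Lemma}

\begin{proof}
For finite sets of plaquettes $D$ and $D',$ we have
\begin{equation}\label{eq:infocov}
\mathcal{I}(P\cap D;\,P\cap D')\leq C\sum_{\sigma\in D,\,\sigma'\in D'}\Cov_\beta(I_\sigma,I_{\sigma'}).
\end{equation}
Indeed, the chain rule writes the left side as a sum of conditional mutual informations between $I_\sigma$ and $I_{\sigma'}.$ The mutual information of two non-constant bits is at most the square of their correlation coefficient. So (\ref{eq:infocov}) follows from Lemma~\ref{lemma:basic}(a) and (b).

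Take $y_1,\ldots,y_M\in\Z^d$ with $\abs{y_i}\leq t/2.$ Let $\alpha_i=P\cap(J+y_i)$ and $Y=f|_{N_t^c}.$ By translation invariance, each $\mathcal{I}(\alpha_i;Y)$ is at least the quantity we wish to bound. The chain rule gives
\[\sum_i\mathcal{I}(\alpha_i;Y)\leq\mathcal{I}(\alpha_1,\ldots,\alpha_M;Y)+\sum_i\mathcal{I}(\alpha_i;\alpha_1,\ldots,\alpha_{i-1}).\]
By the Markov property of the spins, the $\alpha_i$ depend on $Y$ only through the $k$-cells adjacent to $N_t.$ So the first term on the right is at most $C\abs{J}t^{d-1}.$ If the $y_i$ are independent and uniform, then (\ref{eq:infocov}) bounds the mean of the second term by $CM^2\abs{J}^2\chi(\beta)t^{-d}.$ Divide by $M$ and take $M=\lceil t^{d-1/2}\rceil.$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:observables}]
Take $\beta$ and $J$ from Lemma~\ref{lemma:junta}. By Lemma~\ref{lemma:information} and the inequalities of Pinsker and Markov, there is an integer $t$ with $4\leq t\leq(n/\delta)^C$ so that the following holds with probability greater than $3/4$: the law of $f|_{N_{2t}^c}$ given $P\cap J$ is within $\delta/4$ of its unconditional law in total variation. Fix a value $\alpha$ of $P\cap J$ for which both this and the inequality of Lemma~\ref{lemma:junta} hold, and let $\gamma\in\mathcal{C}$ attain the maximum there. Since $W_\gamma=1$ on $V_\gamma,$
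\begin{equation}\label{eq:almostone}
\re\E\left[W_\gamma\mid P\cap J=\alpha\right]\geq 1-\delta/2.
\end{equation}

Let $Q\subset\Z^d$ consist of $0,$ $x,$ and the base points of $J.$ Divide $Q$ into classes by joining points at distance at most $5t,$ and set $r=8t\abs{Q}.$ We may assume that $\abs{x}>r,$ so $0$ and $x$ lie in different classes. Call these classes $1$ and $2.$ Let $B_j$ be the set of $k$-cells within distance $2t$ of class $j,$ and let $B=\bigcup_jB_j\supset N_{2t}.$

Grouping the terms of $\gamma=\ell_0-\ell_x+\partial c$ by class gives $\gamma=\sum_j\gamma_j,$ with $\gamma_j$ supported on $B_j.$ Here $\gamma_1$ is homologous to $\ell_0$ in $X,$ and $\gamma_j$ is a boundary in $X$ for $j\geq 3.$ At most $n$ of the $\gamma_j$ are non-zero.

Given $P\cap J=\alpha$ and the spins outside $B,$ the spins in $B$ have a weight that is a product over plaquettes. A plaquette outside $J$ contributes its usual factor, a plaquette of $\alpha$ contributes the indicator that it is flat, and a plaquette of $J\setminus\alpha$ contributes a constant. The total weight is positive for any outside spins, because all faces of $J$ lie in $B.$

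No plaquette touches two of the sets $B_j,$ so their spins are conditionally independent. Set
\[F_j=\E\left[W_{\gamma_j}\mid P\cap J=\alpha,\ f|_{B^c}\right].\]
This observable depends only on the cells adjacent to $B_j,$ so it is supported within distance $r$ of any point of class $j.$ Adding a cocycle to $f$ preserves the weight. Hence $F_1$ is charged and $F_j$ is neutral for $j\geq 3.$ We discard the indices with $\gamma_j=0,$ for which $F_j=1.$

By conditional independence, (\ref{eq:almostone}) holds with $\prod_jF_j$ in place of $W_\gamma.$ This product is a function of $f|_{N_{2t}^c},$ so removing the conditioning changes its mean by at most $\delta/2.$
\end{proof}

\part{Proof of Sharpness}

\section{Reflection Positivity}\label{sec:RP}

In this section and the next, $\nu=\nu_\beta$ and all constants depend only on $d.$

\subsection{Mirrors}

A \emph{mirror} is a hyperplane $\set{y:y\cdot v=n},$ where $n\in\Z$ and the normal $v$ is $\pm e_i$ or $\pm e_i\pm e_j$ with $i\neq j.$ Its reflection $\theta$ acts on $X,$ on spins, and on observables. We write $\mathsf{T}_y$ for translation by $y.$

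\begin{Lemma}\label{lemma:RP}
If $F$ and $F'$ are supported in opposite open half-spaces of a mirror, then $\nu(\overline{F}\,\theta F)\geq 0$ and
\[\abs{\nu(FF')}^2\leq\nu\left(\overline{F}\,\theta F\right)\nu\left(\overline{F'}\,\theta F'\right).\]
\end{Lemma}

\begin{proof}
Work in a finite box symmetric about the mirror. It suffices to find a $\sigma$-algebra $\mathcal{H}$ given which the two sides are independent and are mirror images in law. Then $\nu(\overline{F}\,\theta F)=\E\abs{\E[F\mid\mathcal{H}]}^2,$ and the Cauchy--Schwarz inequality finishes the proof. For a coordinate mirror, the spins on the cells inside the mirror generate such an $\mathcal{H}.$

A diagonal mirror cuts some cells in half, and we subdivide them. Write the spin of each cut $k$-cell as a sum of spins on its two halves, uniformly at random. Each cut plaquette $\sigma$ contains one new $k$-cell, which lies in the mirror. If $\sigma\in P,$ give that cell the unique spin that makes both halves of $\sigma$ flat. Otherwise give it a uniform spin.

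The joint weight of $P$ and the refined spins is proportional to $(e^\beta-1)^{\abs{P}},$ times a factor $q$ for each cut plaquette in $P,$ times the indicator that all pieces of $P$ are flat. Let $\mathcal{H}$ be generated by the refined spins in the mirror and the states of the plaquettes that are cut by it or contained in it. Given $\mathcal{H},$ the weight is a product of two factors that are exchanged by $\theta.$
\end{proof}

We recall a standard consequence~\cite{FILS}. Translation by $v$ is a self-adjoint contraction for the form in Lemma~\ref{lemma:RP}, so translation by $2v$ has spectrum in $[0,1].$ If $F$ and $F'$ are as in the lemma and $v$ points toward $F',$ it follows that
\begin{equation}\label{eq:spectral}
\nu\left(F\,\mathsf{T}_{2nv}F'\right)=\int_{[0,1]}\lambda^n\,d\varrho(\lambda)\qquad(n\geq 0)
\end{equation}
for a complex measure $\varrho$ of total variation at most one. The measure is positive when $F'=\theta\overline{F}.$

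\subsection{An Infrared Bound}

Let $\theta_n$ be the reflection in $\set{y_1=n}.$ For an observable $F$ supported in $[-\rho,\rho]^d,$ with $\rho$ a positive integer, define
\[g_F(n)=\nu\left(\overline{F}\,\theta_nF\right)\qquad(n>\rho).\]
By (\ref{eq:spectral}), this sequence is non-negative, non-increasing, and convex. The next result is the only place where we use that $d\geq 3.$

\begin{Proposition}\label{prop:infrared}
We have $g_F(n)-g_F(\infty)\leq C(\rho/n)^{1/4}.$
\end{Proposition}

\begin{proof}
The left side is a non-negative Hermitian form in $F.$ Splitting $F$ into even and odd parts, we may assume that $\theta_0F=\pm F.$ We may also assume that $n/\rho$ is large. Define
\[\Gamma(y)=\nu\left(\overline{F}\,\mathsf{T}_{2y}\theta_0F\right)\qquad(y\in\Z^d).\]
Then $g_F(n)=\Gamma(ne_1),$ and $\Gamma$ is even in its first coordinate.

Let $\Delta_v\Gamma(y)=\Gamma(y+v)+\Gamma(y-v)-2\Gamma(y).$ If $v$ is a mirror normal and $y\cdot v\geq 12\rho,$ then
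\begin{equation}\label{eq:differences}
\abs{\Gamma(y+v)-\Gamma(y)}\leq\frac{C}{y\cdot v},\qquad\abs{\Delta_v\Gamma(y)}\leq\frac{C}{(y\cdot v)^2}.
\end{equation}
To see this, write $y=y'+mv$ with $m=\lfloor y\cdot v/4\rfloor.$ A mirror with normal $v$ separates the supports of $F$ and $\mathsf{T}_{2y'}\theta_0F.$ Now apply (\ref{eq:spectral}), together with the bounds $\lambda^m(1-\lambda)\leq C/m$ and $\lambda^{m-1}(1-\lambda)^2\leq C/m^2.$

We claim that, for every $w\in\Z^{d-1},$
\begin{equation}\label{eq:slope}
\abs{\Gamma(12\rho+1,w)-\Gamma(12\rho,w)}\leq\frac{C\rho}{(\rho+\abs{w})^2}.
\end{equation}
For $\abs{w}\leq 50\rho,$ this is (\ref{eq:differences}) with $v=e_1.$ For larger $w,$ choose $e=\pm e_j$ with $j\geq 2$ and $(0,w)\cdot e=\abs{w}.$ We have the operator identity
\[2\Delta_{e_1}=\Delta_{e+e_1}+\Delta_{e-e_1}-(2+\Delta_{e_1})\Delta_e.\]
With (\ref{eq:differences}), it gives $\abs{\Delta_{e_1}\Gamma(i,w)}\leq C/\abs{w}^2$ for $0\leq i\leq 12\rho.$ By evenness, $\Gamma(1,w)-\Gamma(0,w)=\frac12\Delta_{e_1}\Gamma(0,w).$ Summing the second differences proves (\ref{eq:slope}).

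Let $s$ be an integer with $\rho\leq s\leq n/2.$ Let $\tilde F$ be the average of $\mathsf{T}_{(0,2w)}F$ over $w\in\set{1,\ldots,s}^{d-1},$ and set $\tilde g(i)=\nu(\overline{\tilde F}\,\theta_i\tilde F).$ This sequence is also convex for $i>\rho.$ It is an average of $\Gamma(i,w)$ over $\abs{w}<s,$ with weights at most $s^{1-d}.$ By convexity and (\ref{eq:slope}),
\[\tilde g(n)-\tilde g(2n)\leq n\,s^{1-d}\sum_{\abs{w}<s}\frac{C\rho}{(\rho+\abs{w})^2}\leq\frac{Cn\rho}{s^2}\log\frac{2s}{\rho},\]
where the last step uses $d\geq 3.$

Each step $\pm e_j$ is the difference of the normals $e_1\pm e_j$ and $e_1.$ So (\ref{eq:differences}) gives $\abs{g_F(i)-\tilde g(i)}\leq Cs/n$ for $i\in\set{n,2n}.$ Taking $s=\lceil\rho^{1/3}n^{2/3}\rceil,$ we obtain
\[g_F(n)-g_F(2n)\leq C(\rho/n)^{1/3}\log(n/\rho)\leq C(\rho/n)^{1/4}.\]
Sum this over $n,2n,4n,\ldots$ to conclude.
\end{proof}

\begin{Corollary}\label{cor:charged}
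Let $\beta<\beta_c,$ and let $F$ be a charged observable supported in $[-\rho,\rho]^d.$ If $n>\rho$ is an integer and $F'$ is an observable supported in $\set{y_1>n},$ then
\[\abs{\nu(FF')}^2\leq C(\rho/n)^{1/4}.\]
\end{Corollary}

\begin{proof}
By Lemma~\ref{lemma:RP} and Proposition~\ref{prop:infrared}, it suffices to show that $g_F(\infty)=0.$

The sequence $G_\beta(2ne_1)$ is non-increasing by (\ref{eq:spectral}). By (\ref{eq:ES}) and the FKG inequality, $G_\beta(y+y')\geq G_\beta(y)G_\beta(y'),$ and $G_\beta(e_1)>0.$ A positive limit of the sequence would thus give $\inf_yG_\beta(y)>0,$ contrary to $\beta<\beta_c.$ So $G_\beta(2ne_1)\to 0.$

Expand $F$ as a finite linear combination of characters $W_\gamma.$ As $F$ is charged, each $\gamma$ that appears has $\gamma-\ell_0$ annihilated by every cocycle. Cocycles are the characters of the group of chains modulo boundaries, so $\gamma-\ell_0$ is a boundary in $X$ and $\mu_\beta(V_{\gamma-\ell_0})>0.$ For two such cycles, the FKG inequality gives
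\[\mu_\beta\left(V_{\theta_n\gamma'-\gamma}\right)\mu_\beta\left(V_{\gamma-\ell_0}\right)\mu_\beta\left(V_{\gamma'-\ell_0}\right)\leq G_\beta(2ne_1).\]
Hence every term in the expansion of $g_F(n)$ tends to zero.
\end{proof}

\section{Folding}\label{sec:folding}

Call $1-\re\nu(F_1\cdots F_m)$ the \emph{defect} of a family of observables. Suppose that a mirror misses all of their supports. To \emph{fold} the family is to replace the observables on one chosen side by their reflections.

\begin{Lemma}\label{lemma:fold}
Folding multiplies the defect by at most $6.$
\end{Lemma}

\begin{proof}
Let $F$ be the product of the observables that stay, $F'$ the product of those that move, and $\delta$ the defect. By Lemma~\ref{lemma:RP}, $\nu(\overline{F'}\,\theta F')\geq 1-2\delta.$

For $\xi,\zeta,\zeta'$ in the closed unit disk,
\[1-\re(\xi\zeta')\leq 2\left(1-\re(\xi\zeta)\right)+2\left(1-\re(\overline{\zeta}\zeta')\right).\]
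On the unit circle this says $\abs{1-\xi\zeta'}^2\leq 2\abs{1-\xi\zeta}^2+2\abs{\zeta-\zeta'}^2.$ It extends to the disk because both sides are real-affine in each variable. Apply it to $(F,F',\theta F')$ and take expectations.
\end{proof}

\begin{Proposition}\label{prop:defect}
There is a constant $C_1=C_1(d)\geq 1$ so that the following holds for all $\beta<\beta_c.$ Let $F_1,\ldots,F_m$ be observables supported in the cubes $x_j+[-r,r]^d,$ where $m\geq 2,$ $x_j\in\Z^d,$ and $r$ is a positive integer. Suppose that $F_1$ is charged and $F_3,\ldots,F_m$ are neutral. If $\abs{x_1-x_2}\geq C_1m^2r,$ then the defect is at least $m^{-3d}/C_1.$
\end{Proposition}

\begin{proof}
Let $N=\abs{x_1-x_2}$ and $R=10d^2mr.$ We only fold in mirrors of the form $\set{y\cdot v=n}$ with $n\in R\Z.$ Up to sign there are $d^2$ normals $v.$ Translate all the observables by a common vector that is uniform modulo $R.$ The chance that some cube then meets one of these mirrors is at most $d^2m(4r+1)/R<1.$ So we may assume that no cube does, and also that $\abs{x_1}\leq R.$ The family of mirrors is invariant under its own reflections, so the cubes continue to miss it after each fold.

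First fold into $\set{y_i>0}$ for each $i,$ and then into $\set{y_1>y_i}$ for $i=2,\ldots,d.$ These folds preserve $\abs{x_j}.$ Afterwards, each center has non-negative coordinates and first coordinate $\abs{x_j}.$

Next we find a gap. Let $D$ be the largest number of the form $2^iR$ with $D\leq N/(10m).$ Since $\abs{x_1}\leq R,$ one of the $m$ intervals $(3jD,3(j+1)D]$ with $1\leq j\leq m$ contains no $\abs{x_i}.$ Call it $(h,h+3D].$ Say that an observable is \emph{near} if its center lies in $[0,h]^d,$ and \emph{far} otherwise. Then $F_1$ is near. Also, $F_2$ is far, because $\abs{x_2}\geq N-R>h.$

Now we compress the near observables. Let $\rho=2^{-i_0}D,$ where $i_0=i_0(d)$ is chosen below. For $C_1$ large, $\rho$ is a multiple of $R.$ Let $L$ be the least number of the form $2^iR$ with $L\geq h,$ so that $L\leq 6mD.$ For $t=L/2,L/4,\ldots,\rho$ in turn, fold into $\set{y_1>h-t}$ and into $\set{y_i<t}$ for each $i\geq 2.$

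These folds do not change the first coordinate of a far center. They bring all near cubes into $[h-\rho,h]\times[0,\rho]^{d-1}.$ The product $F$ of the near observables is charged, and the product $F'$ of the far ones is supported in $\set{y_1>h+D}.$ By Corollary~\ref{cor:charged},
\[\abs{\nu(FF')}^2\leq C2^{-i_0/4}\leq 1/4\]
for a suitable $i_0.$ So the final defect is at least $1/2.$

We used at most $2d+d\log_2(6m2^{i_0})$ folds. By Lemma~\ref{lemma:fold}, they multiplied the defect by at most $Cm^{d\log_26}\leq Cm^{3d}.$
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{The Free State}

By (\ref{eq:ES}), $G_\beta$ is increasing in $\beta,$ so $\inf_xG_\beta(x)>0$ for all $\beta>\beta_c.$

The formula for the odds in Lemma~\ref{lemma:basic} shows that $\mu_\beta$ lies between two Bernoulli measures, whose densities tend to $0$ as $\beta\to 0$ and to $1$ as $\beta\to\infty.$ Call an edge $e$ of $\Z^d$ open if all plaquettes of $e\times\ell$ lie in $P.$ An open path from $0$ to $x$ implies $V_{\ell_0-\ell_x},$ so $\beta_c<\infty.$ In the other direction, $\ell_0$ is not a boundary in $X.$ The event $V_{\ell_0-\ell_x}$ therefore requires a path of adjacent plaquettes of $P$ from $\ell_0$ to $\ell_x,$ and counting paths shows that $\beta_c>0.$

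Now fix $\beta<\beta_1<\beta_2<\beta_c$ and $x\in\Z^d,$ and set
\[a=2-\log G_\beta(x).\]
For a large enough finite set $E,$ the event that $\ell_0-\ell_x$ bounds a chain supported on $P\cap E$ has $\mu_\beta$-probability at least $e^{-a}.$ Theorem~\ref{thm:coalition} gives a set $S$ with $n=\abs{S}+2\leq a^C$ that satisfies the hypothesis of Proposition~\ref{prop:observables}, after we add $S$ to $E.$

Apply that proposition with $\delta=n^{-3d}/(2C_1).$ It gives a coupling in $[\beta_1,\beta_2]$ and a radius $r\leq a^C.$ If $\abs{x}>C_1n^2r,$ it also gives observables whose defect is at most $\delta,$ which contradicts Proposition~\ref{prop:defect}. Therefore $\abs{x}\leq C_1n^2r\leq a^C.$ That is,
\begin{equation}\label{eq:freedecay}
G_\beta(x)\leq\exp\left(2-\abs{x}^{1/C}\right).
\end{equation}

\subsection{Other Gibbs States}

Fix a finite set $B$ of $k$-cells and arbitrary spins outside it. Let $Z_B(P)$ be the group of cochains that are supported on $B$ and flat on $P.$ In the expansion of the conditional spin measure, a set $P$ of plaquettes touching $B$ has weight $(e^\beta-1)^{\abs{P}}\abs{Z_B(P)},$ provided that the outside spins have an extension that is flat on $P.$ Otherwise its weight is zero.

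The existence of such an extension is a decreasing event, and it always occurs when the outside spins vanish. In that case we obtain the wired PRCM, which is monotonic by the computation in Lemma~\ref{lemma:basic}. Given $P,$ the modulus of the mean of $W_\gamma$ is the indicator of the increasing event that $Z_B(P)$ annihilates $\gamma.$ By the FKG inequality, zero outside spins therefore maximize the modulus of the mean of $W_\gamma.$

It follows that wired expectations decrease with $B.$ Their limit $\nu_\beta^{\mathbf{w}}$ is translation invariant, $\nu_\beta^{\mathbf{w}}(W_\gamma)$ is increasing in $\beta,$ and
\begin{equation}\label{eq:extremal}
\abs{\nu(W_\gamma)}\leq\nu_\beta^{\mathbf{w}}(W_\gamma)
\end{equation}
for every Gibbs state $\nu.$ Apply the same comparison in finite volume to $\gamma=\ell_0-\ell_x,$ with $\ell_x$ outside $B.$ This gives $\nu_\beta^{\mathbf{w}}(W_{\ell_0})\geq\inf_xG_\beta(x),$ which proves the first part of the theorem.

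Let $\beta<\beta_c,$ and choose $s\in(\beta,\beta_c)$ at which the pressure is differentiable. The translation-invariant Gibbs states $\nu_s$ and $\nu_s^{\mathbf{w}}$ then have the same density of flat plaquettes. The free and wired PRCMs at $s$ are stochastically ordered and have the same density, so they are equal.

Hence, for every finite set $S$ of plaquettes, the two states give the same probability to the event that $S$ is flat. The indicator of that event is $q^{-\abs{S}}\sum_cW_{\partial c},$ where $c$ ranges over the chains supported on $S.$ By (\ref{eq:extremal}), the expectations must agree term by term. As $\ell_0-\ell_x$ is a boundary, every Gibbs state $\nu$ at coupling $\beta$ satisfies
\[\abs{\nu\left(W_{\ell_0-\ell_x}\right)}\leq\nu_s^{\mathbf{w}}\left(W_{\ell_0-\ell_x}\right)=G_s(x).\]
The desired decay now follows from (\ref{eq:freedecay}) at $s.$

Finally, (\ref{eq:extremal}) and the FKG inequality for the wired PRCM give
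\[\abs{\nu(W_{\ell_0})}^2\leq\nu_s^{\mathbf{w}}(W_{\ell_0})^2\leq\nu_s^{\mathbf{w}}\left(W_{\ell_0-\ell_x}\right).\]
The right side tends to zero as $\abs{x}\to\infty,$ so $\nu(W_{\ell_0})=0.$ \qed

\end{document}
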